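# The early-stopped Richardson–Lucy algorithm is minimax optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Richardson–Lucy (ML-EM) iteration is the standard method for deblurring photon-count images, and in practice it is regularized by stopping early. We prove that the unmodified iteration, run on raw Poisson data from a flat initial image, attains the minimax rate over Besov classes of positive images of every smoothness $s>0$, with no logarithmic loss. This holds for finitely smoothing kernels of order $a>d$ and for Gaussian-type kernels. We also prove that, for general bounded kernels and data bounded away from zero, the iteration converges strongly and is a regularization method.

## 1. Introduction and results

Let $\kappa(x,y)\ge0$ with $\int\kappa(x,y)\,dy=1$. Put $Af(y)=\int\kappa(x,y)f(x)\,dx$ and $A^*\mu(x)=\int\kappa(x,y)\,d\mu(y)$. Given a data measure $G$, the iteration of Richardson and Lucy [1] is
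$$f_{k+1}=\Phi_Gf_k,\qquad \Phi_Gf:=f\,A^*(G/Af).\tag{1}$$
It is also the EM algorithm for a mixing density. We identify densities with measures, and measure errors by
$$K(p,f)=\int\Big(p\log\frac pf-p+f\Big),\qquad \operatorname{Hel}(p,f)=\|\sqrt p-\sqrt f\|_2 .$$
Recall that $\operatorname{Hel}^2\le K$ and $\|p-f\|_1\le(\|p\|_1^{1/2}+\|f\|_1^{1/2})\operatorname{Hel}(p,f)$.

### Previous results

In finite dimensions, (1) converges to a likelihood maximizer [2]. In the continuum such maximizers are typically singular measures [3], so one must stop early. The best results I know for the ill-posed problem are these.

- Mülthei and Schorr [4] established monotonicity properties. Resmerita, Engl and Iusem [5] obtained a stopping rule for deterministic noise and conditional *weak* convergence, for kernels bounded above and away from zero. See the survey [6].
- Munk and Pricop [7] studied the effect of early stopping in a simplified model. Chae, Martin and Walker [8] proposed the stopped iterate as a density estimator and supported it by simulations.
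- Rates $O(1/k)$ are known for the *objective value* [9]. For an ill-posed problem they do not bound the reconstruction error.
- Reconstruction rates are known for *other* methods: wavelet estimators [10], penalized Newton and Tikhonov methods [11, 12], and entropic Landweber or dual gradient methods [13].

To my knowledge, no rate for the reconstruction error of (1) was known in infinite dimensions, even for exact data. Neither was a general strong convergence theorem.

### Setting

In Theorems 1–3, $x$ and $y$ range over the torus $\mathbb T^d$, $\kappa$ is continuous, and $A1>0$. We assume one of the following.

**(M)** For some $a>d$, $A:H^t\to H^{t+a}$ is an isomorphism for every real $t$, and $\sup_x\|\kappa(x,\cdot)\|_{B^a_{1,\infty}}<\infty$.

**(S)** $A$ is a convolution, and $c\,e^{-C|m|^\beta}\le|\hat\kappa(m)|\le Ce^{-c|m|^\beta}$ for some $\beta,c,C>0$.

Condition (M) allows spatially varying blur. It includes the periodized Matérn kernels of order $a>d$, such as $e^{-|x-y|}$ after normalization. Condition (S) includes the periodized Gaussian, with $\beta=2$.

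Write $B^s=B^s_{2,\infty}$. For $s>0$ and $R\ge2$ let
$$\mathcal F_s(R)=\{f:\ 1/R\le f\le R,\ \|f\|_{B^s}\le R\}.$$
Images with edges are included, since $BV\cap L^\infty\subset B^{1/2}$.

The truth $f^\dagger$ and the initial guess $f_0$ are arbitrary elements of $\mathcal F_s(R)$. They need not be close, and $f_0=1$ is allowed. Put $g=Af^\dagger$. We observe $G=n^{-1}\sum_i\delta_{Y_i}$, where the $Y_i$ form either a Poisson process of intensity $ng$ or, when $\int f^\dagger=1$, an i.i.d. sample of size $n$ from $g$.

Constants $c,C,n_0$, and those implicit in $\lesssim$ and $\asymp$, depend only on $\kappa,d,s,R$.

### New results

**Theorem 1.** Assume (M) and let $s>0$, $n\ge n_0$. Set
$$v(k)=\frac{k^{1/2+d/(4a)}}{\sqrt n},\qquad k_{\max}=\max\{k:v(k)\le1/\log n\},\qquad k_*=\lceil n^{2a/(2s+2a+d)}\rceil .$$

(a) With probability at least $1-n^{-2}$, simultaneously for all $1\le k\le k_{\max}$,
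$$K(f^\dagger,f_k)\le C\Big(k^{-s/a}+\frac{k^{1+d/(2a)}}n\Big).\tag{2}$$

(b) $\mathbb E\operatorname{Hel}^2(f^\dagger,f_{k_*})\le Cn^{-2s/(2s+2a+d)}$. No estimator has a better rate uniformly over $\mathcal F_s(R)$.

(c) Let $\hat k$ be the least $k\ge1$ such that $\operatorname{Hel}(f_k,f_j)\le\Lambda v(j)$ for all $k\le j\le k_{\max}$. If $\Lambda\ge C$, then
$$\mathbb E\operatorname{Hel}^2(f^\dagger,f_{\hat k})\le C\Lambda^2n^{-2s/(2s+2a+d)}.$$

Letting $\Lambda=\Lambda_n\to\infty$ arbitrarily slowly in (c) gives a stopping rule that uses neither $s$ nor $R$.

**Theorem 2.** Assume (S) and let $s>0$, $n\ge n_0$. With probability at least $1-n^{-2}$, for all $1\le k\le\sqrt n/\log n$,
$$K(f^\dagger,f_k)\le C\big((\log(1+k))^{-2s/\beta}+k^2n^{-1}\log n\big).$$
The choice $k=\lceil n^{1/4}\rceil$ attains the minimax rate $(\log n)^{-2s/\beta}$ for $\mathbb E\operatorname{Hel}^2$, for every $s$ and $R$.

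For deterministic data $g^\delta$ with $K(g,g^\delta)\le\delta^2$, denote the iterates by $f_k^\delta$.

**Theorem 3.** Assume (M). For exact data $G=g$ and every $s>0$, we have $K(f^\dagger,f_k)\le Ck^{-s/a}$. If $s>d/2$, then $K(f^\dagger,f^\delta_k)\le C(k^{-s/a}+k\delta^2)$. This is $O(\delta^{2s/(s+a)})$ for $k\asymp\delta^{-2a/(s+a)}$.

The last theorem needs no smoothness, injectivity or lower bound on the solution.

**Theorem 4.** Let $x,y$ range over arbitrary $\sigma$-finite spaces. Let $g,f_0>0$ be integrable, with $\kappa(x,y)\le Bg(y)$ for a constant $B$. Suppose $Af^\dagger=g$ for some $f^\dagger\ge0$ with $K(f^\dagger,f_0)<\infty$. Then there is a solution $f^*$ of $Af^*=g$ such that:

(a) for exact data, $K(f^*,f_k)\to0$, and so $f_k\to f^*$ in $L^1$;

(b) if $k(\delta)\to\infty$ and $k(\delta)\delta^2\to0$ as $\delta\to0$, then $K(f^*,f^\delta_{k(\delta)})\to0$.

**Scope.** The threshold $a>d$ is natural for raw data. For a Matérn kernel with $a<d$, induction gives $f_k\ge c_k\kappa(\cdot,Y_1)^k$. Thus $Af_k(Y_1)=\infty$ after boundedly many steps, and (1) breaks down. I do not treat singular operators such as the Radon transform, or rates for images with zeros.

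### Method

The starting point is the idea of Hohage and Werner [11]. They work directly with the Kullback–Leibler misfit. They reduce Poisson noise to a deterministic *effective noise level*, by concentration that is uniform over all possible iterates. A variational source condition then closes a recursive error inequality.

Their recursion comes from the minimality of a penalized Newton step, and (1) has no penalty. We replace minimality by two tools: an inequality comparing two EM orbits (Lemma 1), and an energy estimate for the accumulated residual (Proposition 5). The latter adapts the dual viewpoint used for mirror descent in [13]. The Cauchy argument in §3 and the variation of constants in §5 are modelled on the Landweber analysis of [14]. The rule in Theorem 1(c) is Lepskiĭ's, as in [11].

## 2. Basic inequalities

Let $\phi(x)=x-1-\log x$, so that $K(p,f)=\int p\,\phi(f/p)$. The integrand is read as $f$ where $p=0$. The log-sum inequality says that taking marginals decreases $K$. In particular $K(Ap,Af)\le K(p,f)$.

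**Lemma 1 (two orbits).** Let $p\ge0$ and $f>0$ be integrable, with $Ap>0$ and $K(p,f)<\infty$. Let $G,G'$ be positive integrable densities with $G/Ap$ bounded. Then
$$K(\Phi_Gp,\Phi_{G'}f)\le\|A^*(G/Ap)\|_\infty K(p,f)-\int\phi\Big(\frac{Af}{Ap}\Big)dG+K(G,G').\tag{3}$$
In the torus setting, (3) also holds for any finite positive measure $G=G'$, provided $\log p$ and $\log f$ are bounded.

*Proof.* We may assume $K(G,G')<\infty$, so all integrals below converge. The functions $\Phi_Gp$ and $\Phi_{G'}f$ are the $x$-marginals of
$$\pi=\frac{p\kappa}{Ap}\,dx\,dG,\qquad \pi'=\frac{f\kappa}{Af}\,dx\,dG'.$$
With $w=A^*(G/Ap)$, the left side of (3) is therefore at most
$$K(\pi,\pi')=K(G,G')+\int wp\log\frac pf-\int\log\frac{Ap}{Af}\,dG .$$
Add the quantity $\int w(f-p)-\int(Af/Ap-1)\,dG$, which vanishes by Fubini. The result is
$$K(G,G')+\int wp\,\phi(f/p)-\int\phi(Af/Ap)\,dG,$$
and (3) follows since $\phi\ge0$. ∎

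Taking $G=q:=Ap$ recovers the known Fejér inequality [4, 5]
$$K(p,\Phi_{G'}f)\le K(p,f)-K(q,Af)+K(q,G').\tag{4}$$
We also use the classical descent inequality, for $q/Af$ bounded above and below:
$$K(\Phi_qf,f)\le K(q,Af)-K(q,A\Phi_qf).\tag{5}$$
To see it, put $f'=\Phi_qf$ and $\pi=f\kappa q/Af$. Then $K(q,Af')\le K(\pi,f'\kappa)=K(\pi,f\kappa)-K(f',f)$, and $K(\pi,f\kappa)=K(q,Af)$.

**Lemma 2.** If $p,f>0$ and $\|\theta\|_\infty\le1$, then
$$\max\{K(p,fe^\theta),K(pe^\theta,f)\}^{1/2}\le e^{2\|\theta\|_\infty}\big(K(p,f)^{1/2}+2\|\theta\|_{L^2(p)}\big).\tag{6}$$

*Proof.* Let $F(u)=e^u-1-u$. One has $|e^u-1|\le F(u)+\sqrt{2F(u)}$. For $|\theta|\le1$ one also has $|e^\theta-1|\le2|\theta|$ and $F(\theta)\le\theta^2$. Hence
$$F(u+\theta)=F(u)+(e^u-1)(e^\theta-1)+F(\theta)\le(1+2|\theta|)\big(\sqrt{F(u)}+2|\theta|\big)^2 .$$
With $u=\log(f/p)$, the two divergences are $\int pF(u+\theta)$ and $\int pe^\theta F(u-\theta)$. Apply Minkowski's inequality. ∎

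If $c\le p,p'\le C$, then $K(p,p')\asymp\|p-p'\|_2^2$. Applying (6) a bounded number of times also gives
$$K(p',f)\lesssim K(p,f)+\|p-p'\|_2^2 .\tag{7}$$

**Lemma 3.** If $q=Ap>0$, $\kappa(x,y)\le Bq(y)$ and $f>0$, then
$$\exp\big(-B(K(p,f)+\|p\|_1)\big)\le Af/q\le B\|f\|_1 .$$

*Proof.* The upper bound is immediate. For the lower bound, apply Jensen's inequality with the probability density $\kappa(\cdot,y)p/q(y)\le Bp$, and use $\log(f/p)\ge-1-\phi(f/p)$. ∎

## 3. Proof of Theorem 4

Constants in this section may depend on $B,g,f^\dagger,f_0$.

**(a)** Put $D_j=K(g,Af_j)$ and $r_j=g/Af_j-1$. By (4), $K(f^\dagger,f_j)$ is bounded and $\sum_jD_j<\infty$. For $j\ge1$ we have $\int f_j=\int g$. Lemma 3 gives $c\le Af_j/g\le C$, so
$$\|r_j\|_{L^2(g)}^2\asymp\|Af_j/g-1\|^2_{L^2(g)}\asymp D_j .$$
By (5), $D_j$ decreases. Also $\int r_jAf_j=0$ for $j\ge1$. Thus, for $m>k\ge1$,
$$K(f_m,f_k)=\sum_{j=k}^{m-1}\int f_m\log(1+A^*r_j)\le\sum_{j=k}^{m-1}\int(Af_m-Af_j)\,r_j\le C\sum_{j\ge k}D_j .$$
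So $(f_k)$ is Cauchy in $L^1$. Its limit $f^*$ solves $Af^*=g$, because $D_k\to0$. Fatou's lemma gives $K(f^*,f_k)\le C\sum_{j\ge k}D_j\to0$.

**(b)** We claim that for each fixed $j$, $\log(f_j^\delta/f_j)\to0$ uniformly as $\delta\to0$. This is trivial for $j=0$. If it holds for $j$, then also $Af_j^\delta/Af_j\to1$ uniformly. Since $g^\delta\to g$ in $L^1$ and $g/Af_j\le C$,
$$\Big\|A^*\Big(\frac{g^\delta}{Af_j^\delta}-\frac g{Af_j}\Big)\Big\|_\infty\le B\int g\,\Big|\frac{g^\delta}{Af_j^\delta}-\frac g{Af_j}\Big|\to0 .$$
As $A^*(g/Af_j)\ge c$, the claim holds for $j+1$.

By (4), $K(f^*,f_k^\delta)\le K(f^*,f_j^\delta)+k\delta^2$ for $k\ge j$. Hence $\limsup_{\delta\to0}K(f^*,f^\delta_{k(\delta)})\le K(f^*,f_j)$ for every $j\ge1$. Let $j\to\infty$. ∎

## 4. Rates under an effective noise level

### Function spaces

From now on we work on $\mathbb T^d$. Fix a smooth even function $\chi$ that equals $1$ for $|m|\le1/2$ and $0$ for $|m|\ge1$. Let $S_L$ be the Fourier multiplier $\chi(m/L)$, let $P_L=S_{2L}-S_L$, and set
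$$\|u\|_{B^t_{r,\infty}}=\Big|\int u\Big|+\sup_{L=1,2,4,\dots}L^t\|P_Lu\|_r .$$
We use the following standard facts [15], for $L\ge1$ and $t>0$.

**(F1)** $\|S_Lu\|_\infty\lesssim L^{d/r}\|u\|_r$ and $\|u-S_Lu\|_r\lesssim L^{-t}\|u\|_{B^t_{r,\infty}}$. If $t>d/r$, then $\|u-S_Lu\|_\infty\lesssim L^{d/r-t}\|u\|_{B^t_{r,\infty}}$. If $\tau>t$, then $\|S_Lu\|_{H^\tau}\lesssim L^{\tau-t}\|u\|_{B^t}$ and $B^\tau\subset H^t\subset B^t$.

**(F2)** Let $Z=H^t$ or $B^t_{r,\infty}$. Then $\|uw\|_Z\lesssim\|u\|_\infty\|w\|_Z+\|w\|_\infty\|u\|_Z$. If $\Gamma$ is smooth on an open interval, $\Gamma(0)=0$, and $u$ takes values in a fixed compact subinterval, then $\|\Gamma(u)\|_Z\lesssim\|u\|_Z$. If also $\Gamma'(0)=0$, these two estimates give $\|\Gamma(u)\|_Z\lesssim\|u\|_\infty\|u\|_Z$.

**(F3)** Multiplication $H^t\times H^\tau\to H^\tau$ is bounded if $t>d/2$ and $|\tau|\le t$.

**(F4)** Complex interpolation between Sobolev spaces gives the intermediate $H^t$. Real interpolation with second index $\infty$ gives $B^t$.

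Under (M), duality and (F4) show that both $A$ and $A^*$ are isomorphisms $H^t\to H^{t+a}$ and $B^t\to B^{t+a}$.

### Admissible data

Let $p$ and $f_0$ take values in $[1/R,R]$, and put $q=Ap$. Choose $M=M(R)$ with $M\ge3(K(p,f_0)+1)$ for all such pairs. Let
$$\mathcal U(p)=\{f:\ \log f\in L^\infty,\ K(p,f)\le M\}.$$
By Lemma 3, every $f\in\mathcal U(p)$ satisfies
$$\|f\|_1\le C,\qquad c\le Af\le C,\qquad c\le A^*(q/Af)\le C .\tag{8}$$
The functions $q/Af$ are equicontinuous, because $\kappa$ is uniformly continuous.

Put $\theta(f)=\log(\Phi_Gf/\Phi_qf)$. Let $\varepsilon\in(0,1]$ be a small constant, fixed by the next two proofs. The constants in those proofs do not depend on $\varepsilon$.

For an integer $N\ge1$ and $0\le v\le\varepsilon$, call $G$ **$(N,v)$-admissible for $p$** if
$$N\|\theta(f)\|_\infty\le\varepsilon,\qquad N\|\theta(f)\|_2\le v+\varepsilon K(p,f)^{1/2}\qquad\text{for all }f\in\mathcal U(p).\tag{9}$$
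Exact data $G=q$ are $(N,0)$-admissible for every $N$. For the iterates (1), write
$$\Delta_k=K(p,f_k),\quad D_k=K(q,Af_k),\quad r_k=\frac q{Af_k}-1,\quad h_k=A^*r_k,\quad\lambda_k=\sum_{j<k}r_j .$$

**Lemma 4.** If $G$ is $(N,v)$-admissible for $p$, then $f_k\in\mathcal U(p)$ for $k\le N$, and
$$\Delta_{k+1}\le\Delta_k-D_k+(\Delta_k+Cv^2)/N\qquad(k<N),\tag{10}$$
$$\Delta_k\le3(\Delta_m+Cv^2)\qquad(m\le k\le N).\tag{11}$$

*Proof.* Suppose $f_k\in\mathcal U(p)$. Since $f_{k+1}=e^{\theta(f_k)}\Phi_qf_k$, inequalities (4), (6) and (9) give
$$\Delta_{k+1}\le e^{4\varepsilon/N}\Big(\sqrt{\Delta_k-D_k}+\frac CN\big(v+\varepsilon\sqrt{\Delta_k}\big)\Big)^2\le\Delta_k-D_k+\frac CN\big(\varepsilon\Delta_k+v\sqrt{\Delta_k}+v^2\big).$$
For small $\varepsilon$ this implies (10). So $\Delta_k+Cv^2$ grows by a factor at most $1+1/N$ per step. If $C\varepsilon^2\le1$, induction gives $\Delta_k\le M$ for all $k\le N$, and (11). ∎

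**Proposition 5.** Let $p,f_0\in\mathcal F_s(R)$. Assume either (M) with $s<a$ and $\Psi(k)=k^{-s/a}$, or (S) with $\Psi(k)=(\log(1+k))^{-2s/\beta}$. If $G$ is $(N,v)$-admissible for $p$, then
$$\Delta_k+\|\lambda_k\|_2^2/k\lesssim\Psi(k)+v^2\qquad(1\le k\le N).$$

*Proof.* By (8), $D_k\asymp\|r_k\|_2^2\asymp\|q-Af_k\|_2^2$. Summing (10) gives $\sum_{j<N}D_j\le C$. Put $E_k=\sum_{j<k}\Delta_j$. Summing (10) with weights $j+1$ gives
$$k\Delta_k+\sum_{j<k}(j+1)D_j\le2E_k+Ckv^2 .\tag{12}$$

*Step 1: a source condition that persists along the orbit.* Since $\log(1+h)=h-\phi(1+h)$,
$$\log(f_k/p)=A^*\lambda_k-b_k+\Theta_k,\tag{13}$$
where
$$b_k=\log(p/f_0)+\sum_{j<k}\phi(1+h_j),\qquad\Theta_k=\sum_{j<k}\theta(f_j).$$
In both cases $A^*$ maps $L^2$ boundedly into $B^s\cap L^\infty$. By (8) and (F2), the norm of $\phi(1+h_j)$ in $B^s\cap L^\infty$ is $\lesssim\|r_j\|_2^2\lesssim D_j$. Therefore
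$$\|b_k\|_{B^s}+\|b_k\|_\infty\le C .\tag{14}$$

Put $w_k=(A^*)^{-1}S_Lb_k$. Under (M), $\|w_k\|_2\lesssim L^{a-s}$, and we take $L=(k+1)^{1/(2a)}$. Under (S), $\|w_k\|_2\lesssim e^{CL^\beta}$, and we take $L=\max\{1,(c\log(k+2))^{1/\beta}\}$ with $c$ small. In both cases (F1) gives
$$\|b_k-A^*w_k\|_\infty\le C,\qquad\|b_k-A^*w_k\|_2^2+\frac{\|w_k\|_2^2}{k+1}\lesssim\Psi(k+1).$$

Let $J_k=\int(f_k-p)\log(f_k/p)$, so $J_k\ge\Delta_k$. The function $\psi=b_k-A^*w_k-\Theta_k$ is uniformly bounded. Distinguishing whether or not $|\log(f_k/p)|\ge2|\psi|$, we get pointwise
$$|(f_k-p)\psi|\le\tfrac12(f_k-p)\log(f_k/p)+C\psi^2 .$$
Also $\int(p-f_k)A^*w_k\lesssim\sqrt{D_k}\,\|w_k\|_2$. For any $\mu\in(0,1)$ we obtain the variational inequality
$$\int(p-f_k)(b_k-\Theta_k)\le\tfrac12J_k+\mu(k+1)D_k+C_\mu\Psi(k+1)+C\|\Theta_k\|_2^2 .\tag{15}$$

*Step 2: $\lambda_k$ grows sublinearly.* The $r_j$ are uniformly bounded and equicontinuous. So $\|r_j\|_\infty>\mu$ forces $D_j\ge c_\mu>0$. Hence $\|r_j\|_\infty\le\mu+C_\mu D_j$, and
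$$\|\lambda_k\|_\infty\le\mu k+C_\mu .\tag{16}$$

*Step 3: the energy estimate.* Since $qr_k=(q-Af_k)+r_k^2Af_k$,
$$\int q\lambda_{k+1}^2-\int q\lambda_k^2=2\int(p-f_k)A^*\lambda_k+2\int\lambda_kr_k^2Af_k+\int qr_k^2 .$$
Insert (13) in the first term and use (15). Use (16) in the second term. The right side is then at most
$$-\Delta_k+C\mu(k+1)D_k+C_\mu\big(D_k+\Psi(k+1)\big)+C\|\Theta_k\|_2^2 .$$
By (9) and Cauchy–Schwarz, $\|\Theta_j\|_2^2\le2v^2+2\varepsilon^2E_j/N$. For both choices of $\Psi$ we have $1+\sum_{j=1}^k\Psi(j)\lesssim k\Psi(k)$. Summing and using (12),
$$\int q\lambda_k^2+E_k\le C(\mu+\varepsilon^2)E_k+C_\mu k\Psi(k)+Ckv^2 .$$
Choose $\mu$ and $\varepsilon$ so that $C(\mu+\varepsilon^2)\le1/2$. This bounds $\|\lambda_k\|_2^2$ and $E_k$, and (12) then bounds $\Delta_k$. ∎

## 5. The exact orbit

Proposition 5 is limited to $s<a$. We now remove this limit for exact data. We also show that the factors in (3) have a bounded product along the orbit.

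**Proposition 6.** Assume (M), $s>d/2$ and $p,f_0\in\mathcal F_s(R)$. Let $p_k=\Phi_q^kf_0$ with $q=Ap$, and let $\Delta_k,D_k,h_k,\lambda_k$ refer to this orbit. Then
$$c\le p_k\le C,\qquad\sum_{k\ge0}\|h_k\|_\infty\le C,\qquad\Delta_k\le C(k+1)^{-s/a}.$$

*Proof.* If $s<a$, let $t=s$. Otherwise fix $t\in(a/2+d/4,\,a)$. Put $\gamma=(t-d/2)/(2a)>0$.

Proposition 5, with smoothness $t$, gives $\Delta_k\lesssim k^{-t/a}$ and $\|\lambda_k\|_2^2\lesssim k^{1-t/a}$. By (4) and (5), $D_k$ decreases and $kD_{2k}\le\Delta_k$. So $D_k\lesssim(k+1)^{-1-t/a}$.

*Step 1: uniform convergence.* Let $k\ge1$, $L=k^{1/(2a)}$ and $u=\log(p_k/p)=A^*\lambda_k-b_k$. By (F1) and (14),
$$\|u-S_Lu\|_\infty\lesssim L^{d/2-a}\|\lambda_k\|_2+L^{d/2-t}\lesssim k^{-\gamma}.$$
Next, $\int\min(u^2,|u|)\lesssim\Delta_k$. Splitting $u$ according to whether $|u|\le1$, we get from (F1)
$$\|S_Lu\|_\infty\lesssim L^{d/2}\Delta_k^{1/2}+L^d\Delta_k\lesssim k^{-\gamma}.$$
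Thus $c\le p_k\le C$, and $z_k:=p_k/p-1$ satisfies
$$\|z_k\|_\infty\lesssim(k+1)^{-\gamma}.\tag{17}$$

*Step 2: summability.* Now (5) gives $\|h_k\|_2^2\lesssim D_k-D_{k+1}$. Also $\|h_k\|_{H^a}^2\lesssim D_k$. With $L=m^{1/(2a)}$, (F1) and Cauchy–Schwarz give
$$\sum_{m\le k<2m}\|h_k\|_\infty\lesssim L^{d/2}\sqrt{mD_m}+L^{d/2-a}m\sqrt{D_m}\lesssim m^{-\gamma}.$$
Summing over dyadic blocks,
$$\sum_{k\ge m}\|h_k\|_\infty\lesssim(m+1)^{-\gamma}.\tag{18}$$
This finishes the proof for $s<a$. Assume from now on that $s\ge a$.

*Step 3: the linearization.* Define $Tz=A^*(A(pz)/q)$. This operator is injective and self-adjoint on $L^2(p)$. Cauchy–Schwarz gives $(A(pz))^2\le qA(pz^2)$, so $0\le T\le I$. We claim that
$$\|(I-T)^k\|_{B^s\to B^s}+(k+1)\|T(I-T)^k\|_{B^s\to B^s}\le C .\tag{19}$$

By (F2), $p^{\pm1}$ are bounded in $B^s$ and $q^{\pm1}$ are bounded in $B^{s+a}$. By (F3), $T:H^\tau\to H^{\tau+2a}$ is therefore an isomorphism for $0\le\tau<s$, with bounds uniform in $p$.

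Let $X_\tau$ be the domain of $T^{-\tau/(2a)}$, normed by $\|T^{-\tau/(2a)}z\|_{L^2(p)}$. Then $X_\tau=H^\tau$ for $\tau=0$ and $\tau=2a$, and by interpolation for all $\tau\in[0,2a]$. Since $X_{\tau+2a}=TX_\tau$, this extends to $0\le\tau<s+2a$.

The spectral theorem gives the bounds (19) on every $X_\tau$, and hence on $L^2$ and $H^{s+a}$. Real interpolation proves (19).

*Step 4: the orbit is bounded in $B^s$.* Let $\omega_k=A(pz_k)/q$. Then $A^*\omega_k=Tz_k$ and $\|\omega_k\|_\infty\le\|z_k\|_\infty$. The iteration reads
$$h_k=-Tz_k+\rho_k,\qquad z_{k+1}=(I-T)z_k+Q_k,$$
where
$$\rho_k=A^*\frac{\omega_k^2}{1+\omega_k},\qquad Q_k=\rho_k+z_kh_k .$$
All these functions lie in $B^s$, by induction and (F2).

Put $\sigma_k=\|\omega_k\|_\infty\|\omega_k\|_2$. Then $\sigma_k\lesssim(k+1)^{-\gamma-1/2-t/(2a)}$, which is summable by the choice of $t$. If $s=a$, then $\|\rho_k\|_{B^s}\lesssim\sigma_k$. If $s>a$, then (F2) and (17) give
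$$\|\rho_k\|_{B^s}\lesssim\|\omega_k\|_\infty\|\omega_k\|_{B^{s-a}}\lesssim(k+1)^{-\gamma}\|Tz_k\|_{B^s}.$$
In both cases the product estimate yields
$$\nu_k:=\|Q_k\|_{B^s}\lesssim\sigma_k+\|h_k\|_\infty\|z_k\|_{B^s}+(k+1)^{-\gamma}\|Tz_k\|_{B^s}.$$

Insert $z_k=(I-T)^kz_0+\sum_{j<k}(I-T)^{k-1-j}Q_j$ and use (19). This gives
$$\nu_k\le\alpha_k+\sum_{j<k}c_{kj}\nu_j,\qquad c_{kj}=C\Big(\|h_k\|_\infty+\frac{(k+1)^{-\gamma}}{k-j}\Big),$$
where $\alpha_k=C(\sigma_k+\|h_k\|_\infty+(k+1)^{-1-\gamma})$ has bounded sum.

By (18), $\sum_{k>j}c_{kj}\le C(j+1)^{-\gamma/2}$. This is at most $1/2$ for $j\ge j_0$, where $j_0$ is a constant. The recursion bounds the first $j_0$ terms $\nu_j$ by a constant. Summing it gives $\sum_{k\le m}\nu_k\le C+\frac12\sum_{k\le m}\nu_k$ for every $m$. Hence $\sum_k\nu_k\le C$, and so $\sup_k\|p_k-p\|_{B^s}\le C$.

*Step 5: the rate.* By (M) and (F1), for every $L\ge1$,
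$$\Delta_k^{1/2}\asymp\|p_k-p\|_2\lesssim L^a\|A(p_k-p)\|_2+L^{-s}\lesssim L^aD_k^{1/2}+L^{-s}.$$
Optimizing in $L$ gives $\Delta_k\lesssim D_k^{s/(s+a)}$. By (4), $\Delta_{k+1}\le\Delta_k-c\Delta_k^{1+a/s}$. By convexity, $\Delta_{k+1}^{-a/s}\ge\Delta_k^{-a/s}+ca/s$ as long as $\Delta_{k+1}>0$. The rate follows. ∎

**Proof of Theorem 3.** The exact-data rate is Proposition 5 for $s<a$ and Proposition 6 for $s\ge a$, with $p=f^\dagger$. For $s>d/2$, Lemma 1 gives
$$K(p_{k+1},f_{k+1}^\delta)\le(1+\|h_k\|_\infty)K(p_k,f_k^\delta)+\delta^2 .$$
Proposition 6 then gives $K(p_k,f_k^\delta)\lesssim k\delta^2$, and (7) concludes the proof. ∎

## 6. Random data are admissible

Let $\xi=G-g$. We use the following concentration inequality. It is due to Reynaud-Bouret for Poisson processes and to Talagrand, in Massart's form, for i.i.d. samples [16].

Let $Z=\sup_\psi|\int\psi\,d\xi|$, where $\psi$ ranges over a class of continuous functions with $\|\psi\|_\infty\le b$ and $\|\psi\|_2\le\sigma$. Since $g\le C$, for every $z>0$,
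$$\mathbb P\Big(Z>C\big(\mathbb EZ+\sigma\sqrt{z/n}+bz/n\big)\Big)\le e^{-z}.\tag{20}$$

For a single function $\psi$ we have $\mathbb EZ\lesssim\sigma/\sqrt n$. For a Fourier multiplier $\mathsf M$ with real even symbol $\mathsf m\in\ell^2$, take the class $\{\mathsf Mu:\|u\|_2\le1\}$. Then $b=\|\mathsf m\|_{\ell^2}$, $\sigma=\|\mathsf m\|_{\ell^\infty}$ and $\mathbb EZ\lesssim b/\sqrt n$. So, with probability at least $1-n^{-3}$,
$$\|\mathsf M\xi\|_2\lesssim n^{-1/2}\big(\|\mathsf m\|_{\ell^2}+\|\mathsf m\|_{\ell^\infty}\sqrt{\log n}\big).\tag{21}$$

Assume (M). To get the sharp variance, we absorb the low frequencies of the noise into the target. Let $\ell_*$ and $\ell_{\max}$ be the least powers of two whose $2a$-th powers are at least $k_*$ and $k_{\max}$, respectively. For dyadic $\ell\in[\ell_*,\ell_{\max}]$ put
$$N_\ell=\lfloor\ell^{2a}\rfloor,\qquad v_\ell=\frac{\ell^{a+d/2}}{\sqrt n},\qquad\zeta_\ell=A^{-1}S_\ell\xi,\qquad p^\ell=f^\dagger+\zeta_\ell .$$
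Then $v_\ell\lesssim1/\log n$ and $v_{\ell_*}\asymp\ell_*^{-s}$. The remaining noise is
$$\eta_\ell:=G-Ap^\ell=(I-S_\ell)\xi .$$
Write $W=B^a_{1,\infty}$. Since $a>d$, this is an algebra of continuous functions.

**Lemma 7.** For $n\ge n_0$, with probability at least $1-n^{-2}$, the following hold for all these $\ell$, all $\psi\in W$, and $t\in\{0,s,d+1\}$:
$$\|\zeta_\ell\|_{H^t}\lesssim\ell^tv_\ell,\qquad N_\ell\|\eta_\ell\|_{H^{-a}}\lesssim v_\ell,\tag{22}$$
$$\|\zeta_\ell\|_\infty\lesssim(\log n)^{-1/2},\qquad N_\ell\Big|\int\psi\,d\eta_\ell\Big|\lesssim(\log n)^{-1/2}\|\psi\|_W .\tag{23}$$

*Proof.* There are $O(\log n)$ values of $\ell$. It suffices to show that each bound fails with probability $O(n^{-3})$.

Since $\ell^d\ge\log n$, (21) gives $\|S_\ell\xi\|_2\lesssim\sqrt{\ell^d/n}$ and $\|\eta_\ell\|_{H^{-a}}\lesssim\ell^{-a}\sqrt{\ell^d/n}$. With (M), this proves (22).

Next, $\zeta_\ell(x)=\int\psi_x\,d\xi$ for a trigonometric polynomial $\psi_x$ of degree at most $\ell$. By (F1) and (M),
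$$\|A^{-1}S_\ell u\|_\infty\lesssim\ell^{d/2}\|A^{-1}S_\ell u\|_2+\ell^{-d/2}\|A^{-1}S_\ell u\|_{H^d}\lesssim\ell^{a+d/2}\|u\|_2 .$$
Hence $\|\psi_x\|_2\lesssim\ell^{a+d/2}$ and $\|\psi_x\|_\infty\lesssim\ell^{a+d}$. Apply (20) with $z=C\log n$ at each point of a grid of mesh $\ell^{-d-1}$. On this grid,
$$|\zeta_\ell|\lesssim v_\ell\sqrt{\log n}+v_\ell\,\ell^{d/2}n^{-1/2}\log n\lesssim(\log n)^{-1/2}.$$
The bound extends to $\mathbb T^d$, because $\|\nabla\zeta_\ell\|_\infty\lesssim\|\zeta_\ell\|_{H^{d+1}}\lesssim\ell^{d+1}v_\ell$.

Finally, by Bernstein's inequality for trigonometric polynomials, $\|P_L\xi\|_\infty$ is at most twice the maximum of $|P_L\xi|$ over a grid of $O(L^d)$ points. Apply (20) there with $z=C\log(nL)$. Simultaneously for all dyadic $L$,
$$\|P_L\xi\|_\infty\lesssim\sqrt{L^d\log(nL)/n}+L^d\log(nL)/n .$$
Since $P_LS_{L/2}=0$ and $a>d$,
$$\Big|\int\psi\,d\eta_\ell\Big|\le\sum_{L\ge\ell}\|\psi-S_{L/2}\psi\|_1\|P_L\xi\|_\infty\lesssim\|\psi\|_W\,\ell^{-a}\sqrt{\ell^d\log n/n}.$$
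Multiplying by $N_\ell$ gives a bound $Cv_\ell\sqrt{\log n}\,\|\psi\|_W$, which proves (23). ∎

On this event, for $n\ge n_0$, there is a constant $R'\ge2R$ such that every $p^\ell$ takes values in $[1/R',R']$ and $p^{\ell_*}\in\mathcal F_s(R')$. We apply §§4–5 with $R'$ in place of $R$. Those results are deterministic, so it does not matter that $p^\ell$ depends on $G$.

**Lemma 8.** On the event of Lemma 7, for $n\ge n_0$, $G$ is $(N_\ell,Cv_\ell)$-admissible for $p^\ell$. If moreover $f\in\mathcal U(p^\ell)$ and $f\le C'$, then $N_\ell\|\theta(f)\|_2\lesssim v_\ell$, with a constant depending on $C'$.

*Proof.* Drop the index $\ell$. Apply (23) to $\psi=\kappa(x,\cdot)w$, and combine (22) with (F3). This gives
$$N\|A^*(w\eta)\|_\infty\lesssim(\log n)^{-1/2}\|w\|_W,\qquad N\|A^*(w\eta)\|_2\lesssim v\|w\|_{H^a}.\tag{24}$$

Let $f\in\mathcal U(p)$. By (M), $A$ maps $L^1$ boundedly into $W$. By (8) and (F2), $1/Af$ and $1/g$ are bounded in $W$. Now
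$$\theta(f)=\log\Big(1+\frac{A^*(\eta/Af)}{A^*(q/Af)}\Big).$$
So for large $n$, (8) and (24) give $|\theta(f)|\lesssim|A^*(\eta/Af)|$ and $N\|\theta(f)\|_\infty\le\varepsilon$.

For the $L^2$ bound, split
$$\frac1{Af}=\frac1g+\frac{A(f^\dagger-f)}{g\,Af}.$$
The first term is bounded in $H^a$. The second has $W$-norm $\lesssim\|f^\dagger-f\|_1\lesssim v+K(p,f)^{1/2}$. Thus (24) gives
$$N\|\theta(f)\|_2\lesssim v+(\log n)^{-1/2}K(p,f)^{1/2},$$
which proves admissibility for large $n$.

If $f\le C'$, then $1/Af$ is itself bounded in $H^a$, and the last claim follows from (24). ∎

## 7. Proofs of Theorems 1 and 2

### Theorem 1(a)

Work on the event of Lemma 7. First take $\ell=\ell_*$, and write $p=p^\ell$, $N=N_\ell$, $v=v_\ell$. We claim that
$$K(p,f_k)\lesssim k^{-s/a}+v^2\qquad(1\le k\le N).\tag{25}$$
For $s<a$ this follows from Proposition 5 and Lemma 8.

For $s\ge a$, let $p_k$ be the exact orbit for the data $Ap$, so that $p_{k+1}=(1+h_k)p_k$. By (4), $p_k\in\mathcal U(p)$. By Proposition 6 and Lemma 8,
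$$\Phi_Gp_k=e^{\theta(p_k)}p_{k+1},\qquad\|\theta(p_k)\|_\infty\le1/N,\qquad\|\theta(p_k)\|_2\lesssim v/N .$$
Lemma 1, with the same data $G$ in both arguments, gives
$$K(\Phi_Gp_k,f_{k+1})\le e^{1/N}(1+\|h_k\|_\infty)K(p_k,f_k).$$
Lemma 2 then gives
$$K(p_{k+1},f_{k+1})^{1/2}\le e^{3/N+\|h_k\|_\infty}\big(K(p_k,f_k)^{1/2}+Cv/N\big).$$
Since $p_0=f_0$ and $\sum_k\|h_k\|_\infty\le C$, we get $K(p_k,f_k)\lesssim v^2$ for $k\le N$. Now (7) and Proposition 6 prove (25).

We have $\|p-f^\dagger\|_2^2\lesssim v^2\asymp N^{-s/a}$. So (7) and (25) give $K(f^\dagger,f_k)\lesssim k^{-s/a}$ for $k\le N$.

For $N<k\le k_{\max}$, let $\ell$ be the least power of two with $\ell^{2a}\ge k$. Then $v_\ell\asymp v(k)$. By (7), (11) and Lemma 8,
$$K(f^\dagger,f_k)\lesssim K(p^\ell,f_k)+v_\ell^2\lesssim K(p^\ell,f_N)+v_\ell^2\lesssim K(f^\dagger,f_N)+v_\ell^2\lesssim v(k)^2 .$$
This proves (2).

### Upper bounds in Theorem 1(b) and (c)

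On the same event, $\operatorname{Hel}(f^\dagger,f_j)\le C_1v(j)$ for $k_*\le j\le k_{\max}$. Moreover $v(k_*)^2\asymp n^{-2s/(2s+2a+d)}$.

If $\Lambda\ge2C_1$, the triangle inequality shows that $\hat k\le k_*$. The definition of $\hat k$ then gives $\operatorname{Hel}(f^\dagger,f_{\hat k})\le(\Lambda+C_1)v(k_*)$.

For every $k\ge1$ we always have $\operatorname{Hel}^2(f^\dagger,f_k)\le R+G(\mathbb T^d)$, and this variable has bounded second moment. By Cauchy–Schwarz, the exceptional event contributes $O(1/n)$ to both risks.

### Upper bounds in Theorem 2

Take $p=f^\dagger$. Under (S) the kernel is smooth, so $\kappa(x,\cdot)/Af$ is bounded in $H^d$, uniformly in $x$ and $f\in\mathcal U(p)$. By (21), with probability at least $1-n^{-3}$,
$$\sup_{f\in\mathcal U(p)}\|\theta(f)\|_\infty\lesssim\|\xi\|_{H^{-d}}\lesssim\sqrt{\log n/n}.$$
For $n\ge n_0$ and $k\le\sqrt n/\log n$, the data are therefore $(k,Ck\sqrt{\log n/n})$-admissible. Proposition 5 gives the stated bound. The expectation is handled as above.

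### Lower bounds

These are standard (compare [10, 17]), and we include them for completeness. In both sampling models, the divergence between the laws of the data under $f,f'\in\mathcal F_s(R)$ is
$$nK(Af,Af')\lesssim n\|A(f-f')\|_2^2 .$$

Under (M), take $\psi=(\nabla^2)^j\psi_0\ne0$ with $\psi_0\in C_c^\infty((0,1)^d)$ and $2j\ge a$. Let $\psi_i=\psi(L\cdot-i)$ be its $L^d$ disjointly supported rescaled copies. They have mean zero. Interpolating between integer orders gives
$$\Big\|\sum_i\pm\psi_i\Big\|_{H^s}\lesssim L^s,\qquad\|\psi_i\|_{H^{-a}}\lesssim L^{-a-d/2}.$$
So for small $c_0$, the probability densities $1+c_0L^{-s}\sum_i\pm\psi_i$ lie in $\mathcal F_s(R)$.

Changing one sign gives a divergence $\lesssim c_0^2nL^{-2s-2a-d}$. It gives a squared Hellinger distance $\asymp c_0^2L^{-2s-d}$, carried by one cell. With $L=\lceil n^{1/(2s+2a+d)}\rceil$, Assouad's lemma [17] bounds the minimax risk below by $cL^{-2s}$.

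Under (S), compare $1$ with $1+c_0L^{-s}\cos(2\pi Lx_1)$, where $L=\lceil(C\log n)^{1/\beta}\rceil$. For large $C$ the divergence between the two laws tends to zero. Le Cam's two-point bound [17] gives a minimax risk of at least $cL^{-2s}$.

This completes the proofs of Theorems 1 and 2. ∎
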